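\documentclass{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\C}{\mathcal{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ones}{\mathbf{1}}
\newcommand{\err}{\mathrm{err}}

\title{Private Prediction for Adaptive Queries\\ from Logarithmically Many Examples}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A private predictor holds a labeled sample and answers classification queries while keeping the entire transcript differentially private.
For a class of VC dimension $d$ and $T$ adaptively chosen queries, the best general sample bound has been of order $d\sqrt T$, and Yan recently asked whether the dependence on $T$ can be polylogarithmic.
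We show that it can: $O(d^{3/2}\log T)$ examples suffice for every class, and $O(d^2\log T)$ suffice under pure privacy.
We then lower the first bound to $d^{1+\eta}\log T$ for any fixed $\eta>0$, up to powers of $\log(d\log T)$, which nearly matches the bound known when all queries are announced in advance.
Our accounting resembles the transaction-fee argument used to bound the loss of private prediction markets.
\end{abstract}

\section{Introduction}

In private prediction~\cite{DF18}, a service trained on sensitive data publishes labels for the points it is asked about, but never publishes a model.
This can be much easier than private learning.
Thresholds on an infinite ordered set cannot be learned privately from any number of examples~\cite{ALMM19}, yet one prediction for a class of VC dimension $d$ needs only $O(d)$ examples.
(In this introduction the accuracy and privacy parameters are constants.)
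The value of the model therefore depends on how the sample must grow with the number of queries $T$.

Composition gives a sample of order $d\sqrt T$~\cite{DF18,BTT18}.
Yan~\cite{Yan26} recently obtained $\tilde O(d^{3.5}\log^{3.5}T)$ for query sequences that are fixed before the interaction begins.
Users of a service, however, choose their questions after seeing earlier answers.
For such adaptive queries Yan handles halfspaces, by a geometric argument, and poses the general case as an open question: does every VC class admit a polylogarithmic dependence on $T$?
The same paper asks whether the dependence on $d$ can be made linear, even for fixed sequences.

We answer the first question affirmatively.
We answer the second up to a factor $d^\eta$, for any fixed $\eta>0$, and do so for adaptive queries.
Our accounting resembles an idea of Frongillo and Waggoner~\cite{FW18} from prediction markets.
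Privacy noise lets each trader extract a little money from a market, but a fixed fee per trade can outweigh this.
The loss is then at most the initial subsidy plus a \emph{negative} multiple of the number of trades, so only boundedly many trades can be informative.
We use fees in two steps, the second loosely inspired by their fee.

First, we let a public market answer the queries, and let the private sample overrule it only when nearly all of an ensemble of teachers agree.
We call such a correction a trade.
Only trades consume privacy.
The difficulty is that a VC class need not have a finite mistake bound, so an adversary may be able to provoke corrections forever.
Each teacher therefore tracks a \emph{liability}, which measures how much the market could still lose on that teacher's own examples.
It vetoes a correction that raises the liability, unless typical examples raise it too.
Vetoes cost little accuracy, and the growth in liability due to noise and dissent is smaller than the fee.
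This caps the number of trades at $O(d)$.

Composition over these trades still costs a factor $\sqrt d$.
Our second step removes almost all of it by charging the examples themselves, according to their influence on each trade, and retiring those that have paid too much.
The decision to retire an example leaks information about other examples.
We therefore also charge small groups of examples, at rates chosen so that the fees cover the leakage that they cause.

\section{Setting}

Let $\C$ be a class of functions $\X\to\{0,1\}$ with VC dimension $d\ge1$.
To avoid questions of measurability we take $\X$ countable.
No bound depends on $\X$, and the proofs apply to any domain on which the rules below are measurable.

A mechanism receives a sample $S\in(\X\times\{0,1\})^n$.
In each round $t=1,\dots,T$ it fixes a hypothesis $h_t$, which it keeps secret, receives a query $x_t$, and publishes $h_t(x_t)$.
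For a distribution $D$ on $\X$ and a target $f^*\in\C$, let $\err(h)=\Pr_{x\sim D}[h(x)\ne f^*(x)]$.
For a set $W$ of labeled points, $D(W)$ is the probability that $(x,f^*(x))\in W$.

\textbf{One-inclusion prediction.}~
There is a deterministic rule $g(U,x)\in\{0,1\}$, independent of the order of the labeled sample $U$, with the following property~\cite{HLW94,Hau95}.
In any finite sequence labeled by a member of $\C$, there are at most $d$ positions whose label $g$ mispredicts when trained on all the other positions.
We extend $g$ arbitrarily to samples that no member of $\C$ fits.

\textbf{Two probability bounds.}~
With $N\ge d$ i.i.d.\ examples labeled by $f^*$, where $N\ge8/a$, the probability that some consistent $f\in\C$ has $\err(f)>a$ is at most $2(2eN/d)^d2^{-aN/2}$~\cite{BEHW89}.

Next, let $S$ have independent entries.
For $I\subseteq[n]$ let $Y_I$ be a bounded function of the entries indexed by $I$, and let $\mu$ be a distribution on sets with $\mu(i\in I)\le q$ for every $i$.
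Finner's generalized H\"older inequality~\cite{Fin92}, with exponents $\mu(I)/q$, states that
\begin{equation}\label{eq:finner}
 \E_S\exp\Bigl(\tfrac1q\,\E_{I\sim\mu}Y_I\Bigr)\le\exp\Bigl(\tfrac1q\,\E_{I\sim\mu}\ln\E_S\,e^{Y_I}\Bigr).
\end{equation}

\textbf{Convention: parameters.}~
We assume $\alpha,\epsilon\in(0,1]$ and $\beta,\delta\in(0,1/2]$, except that $\delta=0$ denotes pure privacy.
A function of a set is \emph{1-Lipschitz} if adding one element changes it by at most $1$.
We have not optimized constants.

\subsection{Prior work}

If all queries are announced in advance, $O(d\log T)$ examples suffice~\cite{BNS21}.
The dependence on $T$ disappears if the queries, or a fixed fraction of them, are drawn from $D$~\cite{NNSY23,Ste24}.
It also disappears if $\C$ has finite Littlestone dimension (see~\cite{MY26,San26} for recent bounds), a condition that excludes thresholds and halfspaces.
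The closest result to ours is the following.

\begin{theorem}[\cite{Yan26}]\label{thm:yan}
For fixed accuracy and privacy parameters, $\tilde O(d^{3.5}\log^{3.5}T)$ examples suffice to answer $T$ obliviously chosen queries for any class of VC dimension $d$.
For halfspaces in $\mathbb R^d$, $\tilde O(d^{5.5}\log T)$ examples suffice to answer $T$ adaptive queries.
\end{theorem}

The proof for general classes halves the number of labelings of the whole query sequence, which is why that sequence must be fixed.
Like~\cite{BTT18,Yan26}, we aggregate teachers trained on subsamples~\cite{NRS07} and use the sparse vector technique, in the following form.

\begin{theorem}[{\cite[Section 3.6]{DR14}}]\label{thm:sparse}
Let $F_1,F_2,\dots$ be adaptively chosen functions of $S$ with sensitivity $1/k$.
The sparse vector algorithm reports whether $F_t+\xi_t$ reaches a given threshold, and halts at the $m$th positive report.
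Here $\xi_t$ is a difference of two Laplace variables that can be drawn before $F_t$ is seen.
The algorithm is $(\epsilon,\delta)$-private with Laplace scales $O(\sqrt{m\ln(1/\delta)}/(k\epsilon))$, and $(\epsilon,0)$-private with scales $O(m/(k\epsilon))$.
\end{theorem}

Several other ingredients are borrowed.
Paying only when a public model errs is the plan of private multiplicative weights~\cite{HR10}.
Describing a label sequence by the rounds in which a base learner errs comes from~\cite{BPS09}, and was combined with one-inclusion prediction for random sequences in~\cite{WHGS23}.
Privacy has been charged to individual records in~\cite{KMS21,FZ21} and to designated outcomes in~\cite{CL23}.
In those individual schemes a record's charge depends only on that record and on public information, whereas ours depends on the other records.
That bagging has small average influence is shown in~\cite{SBW24}, and the distribution we sample from in Section~\ref{sec:fees} is Shearer's~\cite{She85}.

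\subsection{Our setting and desiderata}

We use the model of~\cite{Yan26}.
An \emph{adversary} is a possibly randomized rule that chooses each query from the previous answers.
The rule may be tailored to $D$ and $f^*$, or to the pair of samples in the next definition.

\begin{definition}[Privacy]
A mechanism is \emph{$(\epsilon,\delta)$-private} if $\Pr_S[E]\le e^\epsilon\Pr_{S'}[E]+\delta$ for all samples $S,S'$ that differ in one entry, every adversary, and every set $E$ of transcripts.
\end{definition}

\begin{definition}[Accuracy]
A mechanism is \emph{$(\alpha,\beta)$-accurate} if the following holds for every $D$, every $f^*\in\C$ and every adversary.
When $S$ is drawn i.i.d.\ from $D$ and labeled by $f^*$, with probability at least $1-\beta$ we have $\err(h_t)\le\alpha$ for all $t\le T$.
\end{definition}

\section{Slowly-Growing Sample}\label{sec:market}

This section answers the question about $T$.
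We build a mechanism that stays accurate while making fewer than $m$ trades, where
\[
 a=\alpha/100,\qquad s=\lceil40/a\rceil,\qquad m=2\cdot10^6\,ds=\Theta(d/\alpha).
\]
The analysis allows the ensemble of teachers to change over time, which we will need in Section~\ref{sec:fees}.

\subsection{Mechanism and result}

\textbf{The public market.}~
A \emph{script} $\sigma\in\{0,1,2\}^j$ labels a sequence $x_1,\dots,x_j$ using a memory $U$ that starts empty.
It outputs $g(U,x_i)$ if $\sigma_i=0$, and the opposite label otherwise.
If $\sigma_i=2$, it also stores $x_i$ in $U$ with the label it has just output.
The script \emph{explains} a labeled sequence $Z$ if it reproduces the labels of $Z$.

Draw the entries of $\sigma$ independently, with probabilities $\frac23,\frac16,\frac16$, and let $\pi(Z)$ be the probability that $\sigma$ explains $Z$.
The market keeps a public \emph{ledger} $Q$, which is a labeled sequence, initially empty.
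Writing concatenation as juxtaposition, its \emph{default} $b_Q(x)$ is the label $y$ that maximizes $\pi(Q\,(x,y))$, with ties going to $0$.
In market terms, the price of label $y$ is $\pi(Q\,(x,y))/\pi(Q)$, and the default is the label with the higher price.

\textbf{Liability.}~
Let $\kappa(Z)$ be the least number of nonzero entries in a script that explains $Z$.
Such a script always exists.
For a labeled sequence $U$, the \emph{liability} is
\[
 \Psi(Q,U)=\max\{\kappa(QU') : U'\text{ is a subsequence of }U\}.
\]

\textbf{Teachers.}~
Split $[n]$ into consecutive intervals $P_0,P_1,\dots,P_m$.
A \emph{teacher} is a set $I\subseteq[n]$.
Let $I_l$ be the sequence of examples indexed by $I\cap P_l$, and let $I_{>l}=I_{l+1}\cdots I_m$.
The first $ms$ examples of $I_0$ form the teacher's \emph{holdout}, and $f_I\in\C$ minimizes the error on the holdout, with ties broken by a fixed rule.
When the ledger $Q$ has length $l-1$, the teacher's \emph{costly set} is
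\[
 W_I=\{z\in\X\times\{0,1\} : \Psi(Qz,I_{>l})>\Psi(Q,I_{>l})\}.
\]
The teacher calls $W_I$ \emph{rare} if it contains at most an $a/2$ fraction of the holdout.
It \emph{endorses} $z=(x,y)$ when $f_I(x)=y$, unless $z\in W_I$ and $W_I$ is rare.
A teacher with $|I_0|<ms$ endorses nothing.

\textbf{Trading.}~
A \emph{schedule} is a sequence $\mu_1,\dots,\mu_m$ of distributions on teachers.
Round $t$, with a ledger $Q$ of length $l-1<m$, proceeds as follows.
\begin{enumerate}\setlength{\itemsep}{0pt}
\item Draw a noise value $\xi_t$. Let $F(x)$ be the probability that $I\sim\mu_l$ endorses $(x,1-b_Q(x))$.
\item Define $h_t(x)=1-b_Q(x)$ if $F(x)+\xi_t\ge0.94$, and $h_t(x)=b_Q(x)$ otherwise.
\item Receive $x_t$ and publish $h_t(x_t)$. If this differs from $b_Q(x_t)$, the round is a \emph{trade}, and $(x_t,h_t(x_t))$ is appended to $Q$.
\end{enumerate}
After $m$ trades the mechanism ignores its data and answers $0$.

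In this section every $\mu_l$ is uniform on the same $k$ disjoint teachers.
Each has $ms$ indices in $P_0$ and $s$ indices in every other interval, so $n=2msk$.
The noise is that of Theorem~\ref{thm:sparse}.

\begin{theorem}\label{thm:first}
For every class of VC dimension $d$ and a suitable $k$, this mechanism is $(\epsilon,\delta)$-private and $(\alpha,\beta)$-accurate for $T$ adaptive queries, with
\[
 n=O\biggl(\frac{d^{3/2}\sqrt{\ln(1/\delta)}}{\alpha^{5/2}\,\epsilon}\,\ln\frac T\beta\biggr).
\]
For $\delta=0$, it suffices to take $n=O\bigl(d^2\alpha^{-3}\epsilon^{-1}\ln(T/\beta)\bigr)$.
\end{theorem}

\subsection{Proofs: trade bound, accuracy, privacy}

Three facts drive the argument: each trade carries a fee of $1/5$, the liability moves slowly, and the initial liability is small.
The claims in this section are proved in Appendix~\ref{app:market}.

\begin{claim}[Fee]\label{cl:fee}
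A ledger $Q$ produced by $m$ trades has $\kappa(Q)>m/5$.
\end{claim}

\begin{claim}[Liability]\label{cl:liability}
Inserting an example into $U$ raises $\Psi(Q,U)$ by $0$ or $1$.
Moreover, $\Psi(Qz,U)\le\Psi(Q,zU)\le\Psi(Q,U)+1$ for every example $z$.
\end{claim}

\begin{claim}[Subsidy]\label{cl:subsidy}
If $U$ consists of $N$ i.i.d.\ examples labeled by $f^*$, then $\E\,e^{\Psi(\emptyset,U)}\le e^{2\sqrt{edN}}$.
\end{claim}

Call a schedule \emph{admissible at rate $q$} if it satisfies the following conditions.
\begin{enumerate}\setlength{\itemsep}{0pt}
\item[(A1)] $\mu_l(i\in I)\le q$ for all $i$ and $l$, and $\E_{\mu_1}|I|\le12ms$.
\item[(A2)] $\mu_l(|I_0|<ms)\le0.001$ for all $l$, and $\sum_l\mu_l(|I_l|<s)\le0.001m$.
\item[(A3)] $\sum_{l<m}(\E_{\mu_{l+1}}G_l-\E_{\mu_l}G_l)\le0.02m$ for all 1-Lipschitz functions $G_1,\dots,G_{m-1}$.
\end{enumerate}

\begin{lemma}[Trade bound and accuracy]\label{lem:trades}
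Fix $D$, $f^*$, a deterministic adversary, and a family $\M$ of schedules admissible at rate $q$.
Except with probability $2(T+1)^m|\M|\,e^{-m/(100q)}$ over $S$, the following holds.
Every run whose schedule lies in $\M$, and in which $|\xi_t|\le0.02$ for all $t$, has fewer than $m$ trades and has $\err(h_t)\le\alpha$ for all $t$.
\end{lemma}

\begin{proof}
The adversary is deterministic, and every answer is the default except at a trade.
The times of the trades therefore determine the ledger, without reference to $S$.
So there are at most $(T+1)^m$ possible ledgers, and we may take a union bound over ledgers and schedules.
We exclude three kinds of event, each of probability at most $e^{-m/(100q)}$.

\emph{Unreliable teachers.}
Fix a schedule and a ledger of length $l-1<m$.
Call $I$ \emph{reliable} if $|I_0|\ge ms$, $\err(f_I)\le a$, and its verdict on $W_I$ is sound: $D(W_I)\le a$ if it calls $W_I$ rare, and $D(W_I)\ge a/4$ otherwise.
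Fix $I$ with $|I_0|\ge ms$.
Its holdout is independent of $W_I$, and $as\ge40$.
By the Chernoff bound, the verdict is unsound with probability at most $e^{-ams/12}\le e^{-3m}$.
Since $(2ems/d)^d\le(m/d)^{2d}\le e^m$, we have $\err(f_I)>a$ with probability at most $2e^m2^{-20m}$.
Hence $I$ is unreliable with probability at most $e^{-m}$.

Apply~\eqref{eq:finner} to $Y_I=m\,\ones\{|I_0|\ge ms,\ I\text{ unreliable}\}$, for which $\E e^{Y_I}\le2$.
By Markov's inequality, these teachers have mass at least $0.019$ with probability at most $e^{-(0.019m-\ln2)/q}\le e^{-m/(100q)}$.
Adding the teachers with short holdouts by (A2), we may assume
\begin{equation}\label{eq:reliable}
 \mu_l(\text{unreliable})\le0.02 .
\end{equation}

\emph{Unlucky teachers.}
Fix a schedule and a ledger of length $m$, with prefixes $Q_0,\dots,Q_m$.
Call $I$ \emph{unlucky at $l$} if its costly set for $Q_{l-1}$ has $D(W_I)\ge a/4$ but contains no example of $I_l$.
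Let $u_l=\mu_l(\text{unlucky at }l)$, which depends only on the examples in $P_l,\dots,P_m$.
Given the examples in $P_{l+1},\dots,P_m$, the set $W_I$ is fixed, and $I$ is unlucky with probability at most
$(1-a/4)^{|I_l|}\le e^{-10}+\ones\{|I_l|<s\}$.
An indicator $Y$ satisfies $\ln\E e^Y\le2\,\E Y$.
So~\eqref{eq:finner} bounds the conditional expectation of $e^{u_l/q}$ by $\exp\bigl(\frac2q(e^{-10}+\mu_l(|I_l|<s))\bigr)$.
Integrating out $P_1,P_2,\dots$ in turn and using (A2) gives $\E\exp(\sum_lu_l/q)\le e^{m/(100q)}$.
We may thus assume
\begin{equation}\label{eq:lucky}
 \textstyle\sum_lu_l\le0.02m .
\end{equation}

\emph{Initial liability.}
By (A1) and concavity, $\E_{\mu_1}2\sqrt{ed|I|}\le2\sqrt{12edms}\le m/100$.
Claim~\ref{cl:subsidy} and~\eqref{eq:finner} then let us assume
\begin{equation}\label{eq:initial}
 \E_{\mu_1}\Psi(\emptyset,I_{>0})\le0.02m .
\end{equation}

We have excluded at most $2(T+1)^m|\M|$ events.
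Suppose now that a run makes $m$ trades $z_1,\dots,z_m$, and put $\Psi_l(I)=\Psi(Q_l,I_{>l})$.
With $\psi=\Psi(Q_{l-1},I_{>l})$, Claim~\ref{cl:liability} gives
\[
 \Psi_l(I)\le\psi+\ones\{z_l\in W_I\},\qquad
 \Psi_{l-1}(I)\ge\psi+\ones\{I_l\text{ meets }W_I\}.
\]
For the second inequality, note that every $z$ in $I_l$ satisfies $\Psi(Q_{l-1}z,I_{>l})\le\Psi(Q_{l-1},zI_{>l})\le\Psi_{l-1}(I)$.

So $\Psi_l(I)-\Psi_{l-1}(I)\le1$, and the difference is positive only if $z_l\in W_I$ and $I_l$ misses $W_I$.
If such a teacher endorsed $z_l$, it did not call $W_I$ rare, and it is therefore unreliable or unlucky.
A trade requires $F(x_t)\ge0.92$, so the teachers that did not endorse $z_l$ have mass at most $0.08$.
By~\eqref{eq:reliable}, $\E_{\mu_l}[\Psi_l-\Psi_{l-1}]\le0.1+u_l$.

Each $\Psi_l$ is 1-Lipschitz in $I$, and $\Psi_m(I)=\kappa(Q_m)$ for every $I$.
Summing over $l$ and using~\eqref{eq:lucky}, \eqref{eq:initial} and (A3), we obtain
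\[
 \kappa(Q_m)\le\overbrace{0.02m}^{\text{subsidy}}+\overbrace{0.12m}^{\text{noise and dissent}}+\overbrace{0.02m}^{\text{change of ensemble}}<\overbrace{m/5}^{\text{fees}} .
\]
This contradicts Claim~\ref{cl:fee}, so there are fewer than $m$ trades.

For accuracy, suppose teachers of mass at least $0.96$ endorse $(x,f^*(x))$.
No teacher endorses both labels of $x$.
So $F(x)\ge0.96$ if the default is wrong and $F(x)\le0.04$ if it is right, and in both cases $h_t(x)=f^*(x)$.
By~\eqref{eq:reliable}, an error at $x$ therefore requires reliable teachers of mass more than $0.02$ to withhold their endorsement of $(x,f^*(x))$.
Each reliable teacher does so with probability at most $2a$ over $x\sim D$.
Markov's inequality gives $\err(h_t)\le2a/0.02=\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:first}]
The teachers are disjoint, so $F(x_t)$ has sensitivity $1/k$ given the transcript so far.
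The transcript is a post-processing of the reports of the sparse vector algorithm, and privacy follows from Theorem~\ref{thm:sparse}.

Let $k$ be a large constant times $\sqrt{m\ln(1/\delta)}\,\ln(T/\beta)/\epsilon$, or times $m\ln(T/\beta)/\epsilon$ if $\delta=0$.
Then all $|\xi_t|\le0.02$ except with probability $\beta/2$, and $k\ge100\ln(8T/\beta)$.
The constant schedule is admissible at rate $1/k$.
After we condition on the adversary's coins, Lemma~\ref{lem:trades} fails with probability at most $2(T+1)^me^{-mk/100}\le\beta/2$.
Finally, $n=2msk$ and $ms=\Theta(d/\alpha^2)$.
\end{proof}

\textbf{Limitations of this result.}~
Frongillo and Waggoner go on to remove all dependence on $T$ from their budget.
That is impossible here, even for oblivious queries.

\begin{claim}\label{cl:learner}
If $\X$ is finite and $T\ge8|\X|\ln(50|\X|)$, an $(\epsilon,\delta)$-private and $(\alpha,\beta)$-accurate predictor yields an $(\epsilon,\delta)$-private learner with the same sample size, whose error is at most $200\alpha$ except with probability $\beta+1/25$.
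\end{claim}

For small constant $\alpha,\beta,\epsilon$, learning thresholds with $\delta=0$ takes $\Omega(\log|\X|)$ examples~\cite{FX15}.
So the factor $\log T$ in Theorem~\ref{thm:first} is optimal under pure privacy.
For $\delta$ polynomially small in $n$, the bound of~\cite{ALMM19} gives $\Omega(\log^*T)$ in the same way.
The exponent of $d$, on the other hand, can be improved.

\section{Nearly Linear Sample via Fees on Influence}\label{sec:fees}

Theorem~\ref{thm:first} charges every example for every trade, although a typical example has little influence on any one trade.
We now average over overlapping teachers and charge each example only for its influence.

\begin{theorem}\label{thm:main}
For every integer $R\ge1$ and every class of VC dimension $d$, there is an $(\epsilon,\delta)$-private and $(\alpha,\beta)$-accurate mechanism for $T$ adaptive queries with
\[
 n=O_R\Biggl(\Bigl(\frac d\alpha\Bigr)^{1+1/R}\,\frac{\ln(T/\beta)}{\alpha\,\epsilon}\,
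 \Bigl(\ln\frac{d\ln(8T/\beta)}{\alpha\beta\epsilon\delta}\Bigr)^{2^{R+1}+1}\Biggr).
\]
\end{theorem}

Since $\Omega(d)$ examples are needed even without privacy~\cite{BEHW89}, the exponent of $d$ cannot go below $1$.

\textbf{Proof idea.}~
Under bagging at rate $q$, the squared influences of all the examples on one vote sum to $O(q)$.
So few examples are retired if we retire those whose total squared influence grows large.
But the influence of example $j$ may be due entirely to the presence of example $i$, and then retiring $j$ reveals $i$.
We prevent this by first forbidding $i$ and $j$ to appear in the same teacher.
That decision is protected in turn by forbidding triples, and so on up to sets of size $R$, beyond which influence is negligible.
Teachers are drawn so that a ban involving $i$ has no effect on the run in which $i$ is absent.

\subsection{Mechanism}

Let $\Lambda=20\ln(8T/\beta)$ and $L=C_R\ln\frac{d\Lambda}{\alpha\beta\epsilon\delta}$, and set
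\[
 \Gamma=2^{R+15}L^4,\qquad w=\Gamma^{2^{R-1}},\qquad
 K_j=\frac{\Gamma^{1-2^{j-1}}}{32\Lambda^2L}\quad(1\le j\le R),\qquad
 q=\frac1{w\Lambda L\,m^{1/R}} .
\]
The \emph{credit limits} $K_j$ decrease in $j$ and satisfy
\begin{equation}\label{eq:limits}
 K_1K_{j+1}=K_j^2/\Gamma,\qquad K_R=\Gamma K_1/w .
\end{equation}
Take $|P_l|=\lceil16s/(\epsilon q)\rceil$ for $l\ge1$ and $|P_0|=m|P_1|$, which gives the value of $n$ in Theorem~\ref{thm:main}.
Since $n$ is polynomial in $L$ and $d\Lambda/(\alpha\epsilon)$, we can choose the constant $C_R$ so that
\[
 L\ge R+1,\qquad e^{-L/2}\le\delta/2,\qquad mn^Re^{-L}\le\beta\delta/4 .
\]

Each index is \emph{active} independently with probability $\epsilon/4$, and $V$ is the set of active indices.
The mechanism keeps a secret family of \emph{banned} nonempty subsets of $V$, initially empty.
Let $\Sigma$ be the family of subsets of $V$ that contain no banned set.
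Every real function $\phi$ on subsets of $V$ has a unique expansion $\phi(I)=\sum_{B\subseteq I}\tilde\phi(B)$, and $\tilde\phi(B)$ depends only on the values of $\phi$ on subsets of $B$.
Define the \emph{influence} of a set $A$ by
\[
 F_A=\sum_{B\in\Sigma,\ B\supseteq A}q^{|B|}\,\tilde\phi(B).
\]
Each $A\subseteq V$ with $1\le|A|\le R$ has an account $c_A$, initially $0$.
We run the mechanism of Section~\ref{sec:market} with three changes.
\begin{enumerate}\setlength{\itemsep}{0pt}
\item The value $F(x)$ is $F_\emptyset$ for the function $\phi(I)=\ones\{I\text{ endorses }(x,1-b_Q(x))\}$.
The noise $\xi_t$ is independent and logistic with scale $1/\Lambda$, so a trade occurs with log-odds $\Lambda(F(x_t)-0.94)$.
\item At a trade, each $B$ with $1\le|B|\le R$ incurs the fee $w^{|B|}F_B^2$, computed for the traded query.
This fee is added to $c_A$ for every nonempty $A\subseteq B$.
\item Then each $A\in\Sigma$ with $1\le|A|\le R$ is banned, independently, with log-odds $L(4c_A/K_{|A|}-3)$.
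\end{enumerate}

\subsection{Proofs: accounts, privacy, accuracy}

Call the bans \emph{sparse} if every index shares a banned set with at most $1/(8q)$ other indices.
In that case $F_\emptyset$ is an average over teachers.
The next claim and Claim~\ref{cl:coins} are proved in Appendix~\ref{app:fees}.

\begin{claim}\label{cl:shearer}
If the bans are sparse, there is a probability distribution $\mu$ on subsets of $V$ with $\mu(B\subseteq I)=q^{|B|}\ones\{B\in\Sigma\}$ for all $B$, and $F_\emptyset=\E_\mu\phi$ for all $\phi$.
If $\phi$ takes values in $[0,1]$, then for every index $i$,
\[
 \sum_B(2q)^{-|B|}F_B^2\le1,\qquad\sum_{B\ni i}(2q)^{-|B|}F_B^2\le2q .
\]
If $\phi$ is 1-Lipschitz, then $|F_A|\le q$ for every $A\ne\emptyset$.
\end{claim}

Call a run \emph{regular} if no set $A$ is banned while $c_A\le K_{|A|}/2$, and no set survives its coin toss while $c_A\ge K_{|A|}$.
Each toss violates this with probability at most $e^{-L}$, and there are at most $mn^R$ tosses.
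So on every input, a run is regular except with probability $\beta\delta/4$.

\begin{lemma}[Accounts]\label{lem:accounts}
Throughout a regular run, $c_A\le2K_{|A|}$ for every $A$, the bans are sparse, and there are at most $M=m/(1000Lq)$ of them.
\end{lemma}

\begin{proof}
We use induction on the trades.
If the bans are sparse before a trade, Claim~\ref{cl:shearer} and $2qw\le1$ show that the fees at that trade total at most $2qw$.
They also show that the fees of the sets containing any given index total at most $4q^2w\le K_R$.
A set $A\in\Sigma$ had $c_A<K_{|A|}$ before the trade, by regularity, so it has $c_A\le2K_{|A|}$ afterwards.
If $A\notin\Sigma$, then $F_B=0$ for all $B\supseteq A$, and $c_A$ does not change.

Each fee enters at most $2^R$ accounts, so
\begin{equation}\label{eq:local}
 \textstyle\sum_{A\ni i}c_A\le2^Rc_{\{i\}}\le2^{R+1}K_1 .
\end{equation}
Every banned set has $c_A\ge K_R/2$.
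By~\eqref{eq:limits} and~\eqref{eq:local}, index $i$ lies in at most $2^{R+2}w/\Gamma$ banned sets.
It therefore shares a ban with at most $R2^{R+2}w/\Gamma\le w\le1/(8q)$ indices, which completes the induction.

All the accounts together hold at most $2^{R+1}qwm$.
The number of bans is thus at most
\[
 \frac{2^{R+2}qwm}{K_R}=\frac{qw^2\Lambda^2m}{256L^3}\le\frac m{256L^5q}\le M.\qedhere
\]
\end{proof}

Once $V$ is chosen, the transcript and the bans are generated by coin tosses with prescribed log-odds.
Only the coins that land on $1$ need to be paid for.

\begin{claim}\label{cl:coins}
Let $\PP$ and $\PP'$ be laws of a bounded-length sequence of bits $y_\nu$.
Let $\Delta_\nu$ be the difference between their finite log-odds for $y_\nu=1$, given the same earlier bits.
Suppose that, except with $\PP$-probability $\delta_0$, we have $\max_\nu|\Delta_\nu|\le\frac1{4L}$ and $\sum_\nu y_\nu\Delta_\nu^2\le\frac1{6L}$.
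Then $\PP[E]\le e\,\PP'[E]+e^{-L/2}+\delta_0$ for every event $E$.
\end{claim}

\begin{lemma}[Privacy]\label{lem:privacy}
The mechanism is $(\epsilon,\delta)$-private.
\end{lemma}

\begin{proof}
Let $S$ and $S'$ differ at index $i$.
Fix the adversary's coins and the set $V\setminus\{i\}$.
Let $\PP$ be the law of all trade coins and ban coins on input $S$ when $i$ is active, and $\PP'$ their law when $i$ is inactive.
To put both on one space, let the second process also toss coins for the sets containing $i$.
It uses the log-odds that the first process would use after the same history, and otherwise ignores the results.
This does not change the law of its transcript, and these coins have $\Delta_\nu=0$.

Consider a history that is regular for the first process.
Mark quantities of the second process by a prime, and write $B+i$ for $B\cup\{i\}$.
A teacher's endorsement depends only on its own examples and on the transcript, so $\tilde\phi'(B)=\tilde\phi(B)$ whenever $i\notin B$.
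Also $\Sigma'=\{B\in\Sigma:i\notin B\}$.
Hence
\begin{equation}\label{eq:restrict}
 F'_B=F_B-F_{B+i}\qquad(i\notin B).
\end{equation}

\emph{Trade coins.}
Here $\Delta_\nu=\Lambda F_{\{i\}}$.
Claim~\ref{cl:shearer} gives $|\Delta_\nu|\le2q\Lambda\le1/(4L)$.
The sum of $\Delta_\nu^2$ over the trades is at most $\Lambda^2c_{\{i\}}\le2\Lambda^2K_1=1/(16L)$.

\emph{Ban coins.}
In the rest of the proof, $A$ ranges over sets with $i\notin A$ and $1\le|A|\le R$.
Put
\[
 e_A=\sum_{\text{trades}}\ \sum_{B\supseteq A,\ i\notin B,\ |B|\le R}w^{|B|}F_{B+i}^2 ,
\]
and let $c_{A+i}=0$ when $|A|=R$.
The fees of sets containing $i$ contribute $c_{A+i}$ to $c_A$.
Applying~\eqref{eq:restrict} and Cauchy--Schwarz to the other fees gives
\begin{equation}\label{eq:gap}
 |c_A-c'_A|\le c_{A+i}+2\sqrt{c_Ae_A}+e_A .
\end{equation}
The right side is nondecreasing in time, so we evaluate it at the end of the run.

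Each $B$ appears in at most $2^R$ of the sums $e_A$.
Counted once each, the terms with $|B|<R$ total at most $c_{\{i\}}/w\le2K_1/w$, because $B+i$ was charged $w$ times as much.
By Claim~\ref{cl:shearer}, the terms with $|B|=R$ total at most $mw^R(2q)^{R+2}\le4q^2\le K_1/w$, where we used $2qw\le m^{-1/R}$.
With~\eqref{eq:limits}, this gives $\sum_Ae_A\le3\cdot2^RK_R/\Gamma\le K_R$.
Lemma~\ref{lem:accounts}, \eqref{eq:limits} and~\eqref{eq:local} now yield
\[
 \sum_A\frac{c_{A+i}^2}{K_{|A|}^2}\le\frac2{\Gamma K_1}\sum_Ac_{A+i}\le\frac{4\cdot2^R}\Gamma,
 \qquad
 \sum_A\frac{4c_Ae_A+e_A^2}{K_{|A|}^2}\le\frac9{K_R}\sum_Ae_A\le\frac{27\cdot2^R}\Gamma .
\]
A coin for $A$ has $\Delta_\nu=4L(c_A-c'_A)/K_{|A|}$.
Let $\Delta_A$ be the largest $|\Delta_\nu|$ among these coins.
By~\eqref{eq:gap},
\[
 \sum_A\Delta_A^2\le16L^2\cdot3\cdot\frac{31\cdot2^R}\Gamma\le\frac1{16L^2}.
\]
In particular $\Delta_A\le1/(4L)$.
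Each set is banned at most once, so the same sum bounds the contribution of the ban coins to $\sum_\nu y_\nu\Delta_\nu^2$.

In total $\sum_\nu y_\nu\Delta_\nu^2\le1/(8L)$, and Claim~\ref{cl:coins} gives $\PP[E]\le e\,\PP'[E]+\delta$.
For a set $E$ of transcripts, $\PP'[E]$ does not depend on the $i$th example.
Averaging over whether $i$ is active,
\[
 \Pr\nolimits_S[E]\le\Bigl(1-\frac\epsilon4+\frac{e\epsilon}4\Bigr)\PP'[E]+\delta,\qquad
 \Pr\nolimits_{S'}[E]\ge\Bigl(1-\frac\epsilon4\Bigr)\PP'[E].
\]
The ratio of the two coefficients is at most $1+e\epsilon/3\le e^\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Only accuracy remains.
By the Chernoff bound, except with probability $2(m+1)e^{-s/(8q)}\le\beta/4$, every $P_l$ with $l\ge1$ has between $3s/q$ and $6s/q$ active indices, and $P_0$ has between $3ms/q$ and $6ms/q$.
Fix such a $V$, and fix the adversary's coins.

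A \emph{log} lists banned sets together with the trade at which each was banned.
A sparse log defines a schedule, in which $\mu_l$ is the distribution of Claim~\ref{cl:shearer} for the bans made at the first $l-1$ trades.
Let $\M$ consist of the schedules of all sparse logs with at most $M$ entries.
This family does not depend on $S$, and $|\M|\le(mn^R+1)^M\le e^{LM}=e^{m/(1000q)}$.
By Lemma~\ref{lem:accounts}, every regular run follows a schedule in $\M$.

We check that these schedules are admissible at rate $q$.
Condition (A1) holds because inclusion probabilities are at most $q$ and $q|V|\le12ms$.

For (A2), the inclusion events have nonpositive pairwise covariances, so the variance of $|I_l|$ is at most its mean.
If at most $s/q$ singletons in $P_l$ are banned, that mean is at least $2s$, and Chebyshev's inequality gives $\mu_l(|I_l|<s)\le2/s\le1/2000$.
There are at most $qM/s\le m/2000$ other intervals with $l\ge1$.
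Since $M\le ms/q$, the same argument gives $\mu_l(|I_0|<ms)\le2/(ms)$.

For (A3), impose the bans one at a time.
Banning $A$ changes the expectation of a function by $-F_A$.
For a 1-Lipschitz function this is at most $q$ in absolute value, so the total change is at most $qM\le0.02m$.

Since $\ln(T+1)\le\Lambda\le1/(1000q)$, Lemma~\ref{lem:trades} fails with probability at most $2e^{-m/(125q)}\le\beta/4$.
Some $|\xi_t|$ exceeds $0.02$ with probability at most $2Te^{-0.02\Lambda}$, so the noise must be concentrated a little more tightly than the scale above guarantees for this same $\beta$.
We therefore run the mechanism with $\Lambda=50\ln(8T/\beta)$ in place of $20\ln(8T/\beta)$.
All estimates above use only $\Lambda\ge20\ln(8T/\beta)$, and $n$ changes by a constant factor.
The noise then fails with probability at most $\beta/4$.
The run is irregular with probability at most $\beta/4$, and the four failure probabilities sum to at most $\beta$.
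\end{proof}

\section{Summary and Future Directions}

Every VC class admits a private predictor for $T$ adaptive queries whose sample grows logarithmically in $T$.
A fee on each correction to a public market bounds the number of corrections by $O(d/\alpha)$.
This gives $O(d^{3/2}\log T)$ examples and improves both bounds of Theorem~\ref{thm:yan}.
Fees on the influence of small groups of examples then bring the exponent of $d$ arbitrarily close to $1$.

Several questions remain.
We do not obtain $\tilde O(d\log T)$, because our credit limits shrink doubly exponentially in $R$.
The mechanisms are not computationally efficient, and we do not know whether their dependence on $\alpha$ is optimal.
Finally, the ledger is public, so the queries themselves are not protected.
Yan's question~\cite{Yan26} of whether they can be, at polylogarithmic cost in $T$, is not addressed here.

\appendix

\section{Slowly-Growing Sample}\label{app:market}

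\begin{proof}[Proof of Claim~\ref{cl:fee}]
We have $\pi(Q\,(x,0))+\pi(Q\,(x,1))=\pi(Q)$, and a trade appends a label of price at most $1/2$.
So $\pi(Q)\le2^{-m}$ after $m$ trades.
A single optimal script already gives $\pi(Q)\ge(2/3)^m4^{-\kappa(Q)}$.
Hence $\kappa(Q)\ge m\log_4(4/3)>m/5$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{cl:liability}]
Inserting an example anywhere in a sequence raises $\kappa$ by at most $1$.
Indeed, we can insert a $0$ or a $1$ into the script, whichever produces the right label, and neither changes the memory.

Now insert an example into $U$.
Every old subsequence remains available, and every new subsequence is an old one with one insertion.
So $\Psi$ rises by $0$ or $1$.
Finally, if $U'$ is a subsequence of $U$, then $zU'$ is a subsequence of $zU$, which gives $\Psi(Qz,U)\le\Psi(Q,zU)$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{cl:subsidy}]
We imitate the first-moment bound for the longest increasing subsequence of a random permutation.
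Call a sequence a \emph{chain} if $g$ mispredicts each of its examples when trained on the preceding ones.
Every subsequence of $U$ is explained by a script with entries in $\{0,2\}$, and the examples that this script stores form a chain.
So $\Psi(\emptyset,U)$ is at most the length of the longest subsequence of $U$ that is a chain.

Given $j$ examples labeled by $f^*$, at most $d$ of them can come last in a chain made of all $j$, by the one-inclusion property.
By induction, at most $d^j$ of their orderings are chains.
So $j$ i.i.d.\ examples form a chain with probability at most $d^j/j!$, and
\[
 \E\,e^{\Psi(\emptyset,U)}\le\sum_{j\ge0}e^j\binom Nj\frac{d^j}{j!}
 \le\sum_{j\ge0}\frac{(edN)^j}{(j!)^2}
 \le\biggl(\sum_{j\ge0}\frac{(edN)^{j/2}}{j!}\biggr)^2=e^{2\sqrt{edN}}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Claim~\ref{cl:learner}]
Ask $T$ independent uniform queries, and let $h(x)$ be the majority of the answers given at $x$.
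This is private by post-processing.
By the Chernoff bound, every point is asked at least $T/(2|\X|)$ times, except with probability $1/50$.

Let $Y=\sum_tD(x_t)\ones\{h_t(x_t)\ne f^*(x_t),\ \err(h_t)\le\alpha\}$.
Since $x_t$ is independent of $h_t$, we have $\E Y\le\alpha T/|\X|$, so $Y\le50\alpha T/|\X|$ except with probability $1/50$.
Suppose both events hold and all $h_t$ are accurate.
Each point that $h$ mislabels received at least $T/(4|\X|)$ wrong answers, so $\err(h)\le4|\X|Y/T\le200\alpha$.
\end{proof}

\section{Nearly Linear Sample}\label{app:fees}

\begin{proof}[Proof of Claim~\ref{cl:shearer}]
The existence of $\mu$ follows from a standard induction of local-lemma type (see~\cite{She85}, and~\cite{GMPST24} for hypergraphs), which we include in full.

Let $p=2q\le1/4$.
Join two indices if they share a banned set, so that the resulting graph has maximum degree at most $1/(4p)$.
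Consider the nonempty downward-closed families $\Theta$ of subsets of $V$ whose minimal non-members are cliques of this graph, where singletons count as cliques.
The family $\Sigma$ is one of them.
They are closed under deletion, $\Theta-v=\{B\in\Theta:v\notin B\}$.
When $\{v\}\in\Theta$, they are also closed under taking the link $\Theta/v=\{B:v\notin B,\ B+v\in\Theta\}$.
With $Z(\Theta)=\sum_{B\in\Theta}(-p)^{|B|}$, we show that
\[
 0<(1-2p)\,Z(\Theta-v)\le Z(\Theta)\le Z(\Theta-v)\qquad\text{for all }v,
\]
by induction on the number of singletons in $\Theta$.

If there are none, then $Z(\Theta)=Z(\Theta-v)=1$.
If $\{v\}\in\Theta$, then $Z(\Theta)=Z(\Theta-v)-pZ(\Theta/v)$.
Deleting all neighbors of $v$ from $\Theta-v$ and from $\Theta/v$ leaves the same family $\Theta_0$, because minimal non-members are cliques.
By the induction hypothesis,
\[
 0<Z(\Theta/v)\le Z(\Theta_0)\le(1-2p)^{-\deg v}Z(\Theta-v)\le2Z(\Theta-v).
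\]
This proves the inequalities for $v$, and in particular $Z(\Theta)>0$.
For $\{v\}\notin\Theta$ they then follow from $\Theta-v=\Theta$.

Define $\mu'(J)=\sum_{B\in\Sigma,\,B\supseteq J}(-1)^{|B|-|J|}p^{|B|}$.
This is $0$ for $J\notin\Sigma$.
For $J\in\Sigma$ it is $p^{|J|}$ times the value of $Z$ on an iterated link, and so is positive.
M\"obius inversion gives $\sum_{J\supseteq B}\mu'(J)=p^{|B|}\ones\{B\in\Sigma\}$, and the case $B=\emptyset$ shows that $\mu'$ is a probability distribution.
Draw $J\sim\mu'$, and let $\mu$ be the law of a uniformly random subset $I$ of $J$.
Then $\mu(B\subseteq I)=q^{|B|}\ones\{B\in\Sigma\}$, and hence $\E_\mu\phi=F_\emptyset$.

For the bounds, restrict $\phi$ to the cube of subsets of $J$, with the uniform measure and the characters $\chi_A(I)=\prod_{v\in A}(2\cdot\ones\{v\in I\}-1)$.
Since $\ones\{B\subseteq I\}=2^{-|B|}\sum_{A\subseteq B}\chi_A(I)$, the Fourier coefficients are
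\[
 \hat\phi_J(A)=\sum_{B:\,A\subseteq B\subseteq J}2^{-|B|}\tilde\phi(B),
\]
which we read as $0$ when $A\not\subseteq J$.
Taking expectations gives $F_A=\E\,\hat\phi_J(A)$.
Since $\Pr[A\subseteq J]\le(2q)^{|A|}$, Cauchy--Schwarz gives $(2q)^{-|A|}F_A^2\le\E\,\hat\phi_J(A)^2$.

If $\phi$ takes values in $[0,1]$, Parseval's identity gives $\sum_A\hat\phi_J(A)^2\le1$ and $\sum_{A\ni i}\hat\phi_J(A)^2\le\ones\{i\in J\}$.
The two stated sums follow.
If $\phi$ is 1-Lipschitz and $A\ne\emptyset$, pairing sets that differ in one fixed element of $A$ gives $|\hat\phi_J(A)|\le\frac12\ones\{A\subseteq J\}$.
So $|F_A|\le q$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{cl:coins}]
Consider one bit $y$, with conditional mean $p$ under $\PP$ and with $|\Delta|\le1/(4L)$.
Its log-likelihood ratio is
\[
 \ell=y\Delta+\ln\bigl(1+p(e^{-\Delta}-1)\bigr)\le y\Delta-p(\Delta-\Delta^2).
\]
Put $u=L(\Delta-\Delta^2)$.
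Then $|u|\le\frac54L|\Delta|\le\frac12$, so $\ln(1+u)\ge u-u^2\ge L\Delta-3L^2\Delta^2$.
Conditionally on the earlier bits,
\[
 \E\exp(L\ell-3L^2y\Delta^2)\le e^{-pu}\bigl(1-p+pe^{L\Delta-3L^2\Delta^2}\bigr)\le e^{-pu}(1+pu)\le1 .
\]
The product of the factors $\exp(L\ell_\nu-3L^2y_\nu\Delta_\nu^2)$, taken over the coins with $|\Delta_\nu|\le1/(4L)$, is therefore a supermartingale under $\PP$.
Its final value is at most $e^{L/2}$, except with probability $e^{-L/2}$.
When this bound and the hypothesis of the claim both hold, $L\sum_\nu\ell_\nu\le L/2+3L^2/(6L)=L$.
So the likelihood ratio is at most $e$ outside a set of $\PP$-probability $e^{-L/2}+\delta_0$.
\end{proof}

\end{document}
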